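\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{llem}{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\nd}{\noindent}

\begin{document}

\title[Resolution up to quotient singularities]{Resolution up to quotient singularities in positive characteristic}
\author{Claude}
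\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14E15, Secondary 14G17, 14E20, 14A20}

\keywords{alteration, resolution of singularities, quotient singularity,
wild ramification, elementary fibration.}

\begin{abstract}
An \textit{alteration} is a proper, surjective, generically finite
morphism of varieties.
In 1996, de Jong used alterations to resolve singularities in characteristic $p>0$
up to a finite group quotient and a purely inseparable extension of the function field.
We show that, over a perfect field, the inseparable extension is unnecessary:
every variety $X$ admits a projective birational morphism $Y/G\to X$,
where $Y$ is smooth and $G$ is a finite group.
In particular, every such variety, of any dimension,
has a resolution by a smooth Deligne--Mumford stack.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Let $k$ be a perfect field of characteristic $p>0$,
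and $X$ a {\it variety} over $k$,
i.e., an integral separated $k$-scheme of finite type.
A morphism $Y\to X$ of varieties is called an {\it alteration}
if it is proper, surjective and generically finite,
and a {\it resolution} if moreover it is birational and $Y$ is smooth.

In 1964, Hironaka~\cite{Hironaka} constructed resolutions in characteristic zero.
In characteristic $p$, they exist when $\dim X\le 3$ (see \cite{CP}).
In 1996, de Jong~\cite{dJ} obtained two substitutes that hold in every dimension.
The first is an alteration $Y\to X$ with $Y$ smooth and $k(Y)/k(X)$ separable.
The second is an alteration $Y\to X$ with $Y$ smooth,
invariant under a finite group $G$ acting on $Y$,
such that $k(Y)^G/k(X)$ is purely inseparable
(see also \cite{AO,dJ2}).
Gabber~\cite{IT10} and Temkin~\cite{Temkin} later refined the first result
by controlling the primes dividing the degree,
but their alterations are not Galois in general.
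This leaves the question whether the two properties can be achieved at once,
i.e., whether singularities can be resolved birationally up to quotient singularities.
Knaf--Kuhlmann~\cite{KK} proved the analogous statement along a single valuation.
We answer the global question in the affirmative.

\begin{thm}\label{thm:intro}
For every variety $X$ over $k$,
there exist a smooth quasi-projective variety $Y$,
a finite group $G$ acting faithfully on $Y$,
and a $G$-invariant projective morphism $Y\to X$
such that $Y/G\to X$ is birational.
\end{thm}

The order of $G$ may be divisible by $p$,
and we do not resolve the singularities of $Y/G$.
Below we state sharper versions of Theorem~\ref{thm:intro}
and the fibration theorem on which they rest.

\begin{notation}
(i) Varieties need not be geometrically connected.
Morphisms and group actions are over $k$.

\nd (ii) A {\it cover} is a finite \'etale morphism $V\to U$ of smooth varieties.
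It is {\it Galois} if $k(V)/k(U)$ is Galois.
For an open subset $U'$ of $U$, we denote its preimage by $V_{U'}$.

\nd (iii) ``snc'' stands for ``strict normal crossings''.
If a group $G$ acts, a $G$-stable snc divisor is {\it $G$-strict}
if distinct irreducible components in the same orbit are disjoint.
\end{notation}

\subsection{Good compactifications}

Let $G$ be a finite group acting on a smooth variety $V$.

\begin{definition}
A {\it good compactification} of $(V,G)$ is a smooth projective variety $\ol{V}$
containing $V$ as an open subset,
such that the action of $G$ extends to $\ol{V}$
and $\ol{V}\sm V$ is a $G$-strict snc divisor.
\end{definition}

The next statement is the one that we prove by induction on the dimension.

\begin{thm}\label{thm:open}
Let $U$ be a smooth quasi-projective variety,
$\Sigma \subset U$ a finite set of closed points,
$V\to U$ a cover,
and $\mu :V\to P$ a morphism to a projective $k$-scheme.
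Then, there exist a dense open subset $U'\supset \Sigma $ of $U$,
a Galois cover $V'\to U'$ with group $G$,
and a $U$-morphism $V'\to V$ with the following properties$:$

\nd {\rm (i)} $(V',G)$ has a good compactification $\ol{V'}$.

\nd {\rm (ii)} The composite $V'\to V\to P$ extends to a morphism $\ol{V'}\to P$.
\end{thm}

\subsection{Equivariant alterations}

Let $H$ be a finite group acting faithfully on a variety $X$,
and $Z\subsetneq X$ an $H$-stable closed subset.
De Jong's equivariant theorem contains the following statement.

\begin{thm}[{\cite[Theorem 7.3]{dJ}}]\label{thm:dJ}
Assume that $k$ is algebraically closed.
Then, there exist a smooth variety $Y$ with an action of a finite group $G$,
a surjection $G\to H$, and an equivariant alteration $\pi :Y\to X$
such that $\pi ^{-1}(Z)$ is a $G$-strict snc divisor
and $k(Y)^G$ is purely inseparable over $k(X)^H$.
\end{thm}

Our main theorem removes the inseparable extension,
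and also controls the locus over which $\pi $ is \'etale.
Theorem~\ref{thm:intro} is the case where $H$ is trivial and $Z=\Sigma =\emptyset $.

\begin{thm}\label{thm:main}
Let $\Sigma \subset X\sm Z$ be a finite set of smooth closed points
with trivial inertia groups in $H$.
If $\Sigma \ne \emptyset $, assume that $X$ is quasi-projective.
Then, there exist a smooth projective variety $\ol{Y}$
with a faithful action of a finite group $G$,
a $G$-stable dense open subset $Y$,
a surjection $G\to H$,
and an equivariant projective alteration $\pi :Y\to X$
with the following properties$:$

\nd {\rm (i)} $k(Y)^G=k(X)^H$.

\nd {\rm (ii)} $\pi ^{-1}(Z)\cup (\ol{Y}\sm Y)$ is a $G$-strict snc divisor.

\nd {\rm (iii)} $\pi $ is finite \'etale over a dense open subset containing $\Sigma $.
\end{thm}

Alterations that are \'etale near a prescribed smooth point
were constructed earlier by Bhatt--Snowden~\cite{BS}.

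\subsection{Elementary fibrations}

Following de Jong, we fiber a variety in curves
and apply the moduli theory of stable curves.

\begin{definition}
A morphism $V\to B$ of smooth varieties is an {\it elementary fibration}
if $V$ is a dense open subset of a $B$-scheme $\cD $, called its {\it completion},
such that $\cD \to B$ is smooth and projective of relative dimension one,
and $E:=(\cD \sm V)_{\rm red}$ is finite \'etale over $B$.
We allow the fibers to be disconnected.
The fibration is {\it well marked} if every connected component
of every geometric fiber of $\cD \to B$ contains at least three points of $E$.
\end{definition}

\begin{thm}[{Artin \cite[Proposition 3.3]{Artin}}]
Assume that $k$ is algebraically closed.
Then, every closed point of a smooth variety of positive dimension
has an open neighborhood that admits an elementary fibration.
\end{thm}

If $U\to B$ is an elementary fibration
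and $V\to U$ is a cover that is tame along the boundary,
then $V\to B$ is an elementary fibration by Abhyankar's lemma.
This fails for wild covers.

\begin{example}\label{ex:fail}
Let $U:=\Spec k[x,h^{\pm 1}]$,
and let $V\to U$ be the Galois cover given by $z^p-h^{p-1}z=x$.
The function $x$ defines an elementary fibration $U\to \A ^1$.
The curve $z^p-h^{p-1}z=x$ over $k(x)$ is regular,
and its point $h=0$ has residue field $k(x^{1/p})$.
Hence, $V\to \A ^1$ is not an elementary fibration,
even after a generically \'etale base change.
\end{example}

An equivariant construction needs an invariant fibration,
i.e., one that comes from the quotient.
The phenomenon in Example~\ref{ex:fail} then forces an inseparable base change,
which is how inseparability enters Theorem~\ref{thm:dJ}.
We avoid it by letting the fibration depend on the cover.

\begin{thm}\label{thm:key}
Let $U$ be a smooth quasi-projective variety of dimension $n\ge 1$,
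$\Sigma \subset U$ a finite set of closed points,
and $V\to U$ a cover.
Then, there exist a dense open subset $U'\supset \Sigma $ of $U$,
an open subset $B$ of $\A ^{n-1}$, and a morphism $g:U'\to B$
such that the composite $V_{U'}\to U'\to B$
is a well marked elementary fibration.
\end{thm}

All fibers of $g$ will meet the boundary of $U$ in the same points,
where they have contact of high order with one curve defined over $k$.
By Krasner's lemma, the cover then ramifies on each fiber
exactly as it does on this curve.
Since $k$ is perfect, no inseparable residue field appears.
Curves with high tangency at infinity were used in a related way by Achinger~\cite{Achinger},
to make the direct images of a wildly ramified local system on $\A ^n$ locally constant.

Theorem~\ref{thm:key} is the subject of Part 1.
In Part 2, we deduce Theorems~\ref{thm:open} and~\ref{thm:main} from it
and list some consequences.

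\part{Elementary fibrations adapted to a cover}

In \S~\ref{sect:principle}, we give a criterion for the normalization
of a family of curves to be smooth.
We recall the Bertini theorem in \S~\ref{sect:preliminary},
and construct a family satisfying the criterion in \S~\ref{sect:proof of key}.

\section{Principle}\label{sect:principle}

We begin with a standard form of Krasner's lemma.

\begin{lem}\label{lem:Krasner}
Let $R$ be a ring that is $h$-adically complete for some $h\in R$,
and let $F,F_0\in R[T]$ be monic of the same degree.
If $\disc F$ divides $h^r$ and $F\equiv F_0\pmod{h^{2r+1}}$,
then $R[T]/(F)$ and $R[T]/(F_0)$ are isomorphic $R$-algebras.
\end{lem}
\begin{proof}
Let $\theta $ be the image of $T$ in $S:=R[T]/(F)$, and set $\delta :=F'(\theta )$.
The element $\delta $ divides its norm $\pm \disc F$,
so $h^{2r+1}S\subset \delta ^2hS$.
Hence, $F_0(\theta )=\delta ^2ha$ and $F_0'(\theta )=\delta +\delta ^2hb$
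for some $a,b\in S$.
Taylor expansion gives
$$
F_0(\theta +\delta y)=\delta ^2\bigl( ha+(1+\delta hb)y+y^2\Phi (y)\bigr)
\quad \text{for some }\Phi \in S[y].
$$
Modulo $h$, the polynomial in parentheses vanishes at $0$ with derivative $1$.
Since $S$ is $h$-adically complete, it has a root $y_0\in hS$ by Hensel's lemma.
Then, $T\mapsto \theta +\delta y_0$ defines a homomorphism $R[T]/(F_0)\to S$.
It is surjective modulo $h$, and hence surjective by Nakayama's lemma.
Both sides are free $R$-modules of the same finite rank, so it is bijective.
\end{proof}

Let $B$ be a nonempty affine open subset of $\A ^{n-1}$,
and $Q$ a domain that is smooth over $\cO (B)$ of relative dimension one.
Take $0\ne h\in Q$ and a monic polynomial $F\in Q[T]$.

\begin{definition}\label{def:constant}
For $N\ge 1$, we say that $(Q,h,F)$ is {\it constant to order} $N$
if there exist a finite extension $\kappa $ of $k$ and an isomorphism
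\begin{equation}\label{eq:constant}
Q/h^NQ\simeq \bigl( \kappa [h]/(h^N)\bigr) \otimes _k\cO (B)
\end{equation}
of $\cO (B)[h]$-algebras that sends the coefficients of $F$
into $\kappa [h]/(h^N)$.
\end{definition}

\begin{prop}\label{prop:principle}
Assume that $F$ is irreducible over the fraction field $K$ of $Q$,
that $\disc F$ divides $h^r$,
and that $(Q,h,F)$ is constant to order $2r+1$.
Let $Q'$ be the integral closure of $Q$ in $K[T]/(F)$,
and set $E:=(\Spec Q'/hQ')_{\rm red}$.
Then, $E$ is finite \'etale over $B$,
and $\Spec Q'\to B$ is smooth at every point of $E$.
\end{prop}
\begin{proof}
Set $N:=2r+1$ and $A:=\kappa \otimes _k\cO (B)$.
Let $R$ be the $h$-adic completion of $Q$.
Since $\kappa /k$ is separable,
the map $\kappa \to Q/h^NQ$ given by (\ref{eq:constant}) lifts uniquely to $R$.
This yields an $\cO (B)$-algebra map $A\to R$ inducing $A\simeq R/hR$.
As $h$ is a nonzerodivisor of $R$, we get $R=A[[h]]$.
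By assumption, $F\equiv F_0\pmod{h^N}$ for some monic $F_0\in \kappa [[h]][T]$
of the same degree.
Thus, Lemma~\ref{lem:Krasner} gives
\begin{equation}\label{eq:iso}
R[T]/(F)\simeq R\otimes _{\kappa [[h]]}\kappa [[h]][T]/(F_0).
\end{equation}

Set $\Lambda :=R[1/h][T]/(F)$, which is \'etale over $R[1/h]$.
We compute the integral closure of $R$ in $\Lambda $ in two ways.
First, $Q[1/h][T]/(F)$ is \'etale over $Q[1/h]$,
so it is normal and equals $Q'[1/h]$.
The $h$-adic completion $R':=Q'\otimes _QR$ of $Q'$
is therefore finite over $R$ with $R'\subset R'[1/h]=\Lambda $.
It is normal, since $Q'$ is normal and excellent (see \cite[7.8.3]{EGA}).
Hence, $R'$ is the integral closure of $R$ in $\Lambda $.

Next, (\ref{eq:iso}) shows that $\disc F_0\ne 0$.
Thus, $\kappa ((h))[T]/(F_0)$ is a product of finite separable extensions of $\kappa ((h))$.
Since $\kappa $ is perfect, the integral closure of $\kappa [[h]]$ in it
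is isomorphic to $\prod _j\kappa _j[[u_j]]$ as a $\kappa $-algebra,
where each $\kappa _j$ is a finite extension of $\kappa $.
Set $A_j:=\kappa _j\otimes _k\cO (B)$.
We have $R\otimes _{\kappa [[h]]}\kappa _j[[u_j]]=A_j[[u_j]]$,
because both rings are $h$-adically complete and $h$-torsion free,
and they agree modulo $h$.
These rings are regular and finite over $R$.
By (\ref{eq:iso}), their product is also the integral closure of $R$ in $\Lambda $.
Therefore,
\begin{equation}\label{eq:completion}
R'\simeq \prod _jA_j[[u_j]]\quad \text{as $R$-algebras.}
\end{equation}

Since $h$ is a unit times a positive power of $u_j$ in the $j$th factor,
(\ref{eq:completion}) gives $E=\bigsqcup _j\Spec A_j$.
This is finite \'etale over $B$, as each $\kappa _j/k$ is separable.
By (\ref{eq:completion}), $\Spec Q'$ is also regular,
and hence smooth over $k$, at each closed point $y$ of $E$.
The differential of $\Spec Q'\to B$ at $y$ is surjective,
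because its restriction to the tangent space of $E$ is bijective.
Hence, this morphism is smooth along $E$.
\end{proof}

\section{Preliminary}\label{sect:preliminary}

A hypersurface is {\it transverse} to a smooth subscheme $T$ of $\PP ^m$
if its scheme-theoretic intersection with $T$
is empty or smooth of codimension one in $T$.
We need the Bertini theorem in the following form.

\begin{lem}\label{lem:Bertini}
Let $T_1,T_2\subset \PP ^m$ be smooth locally closed subschemes,
each of pure positive dimension.
Let $\Sigma \subset T_1\sm \ol{T_2}$ and $\Sigma '\subset \PP ^m\sm \Sigma $
be finite sets of closed points.
Then, there exist hypersurfaces of arbitrarily large degree
that contain $\Sigma $, miss $\Sigma '$, and are transverse to $T_1$ and $T_2$.
\end{lem}
\begin{proof}
For finite $k$, this is a special case of
Poonen's theorem with Taylor conditions \cite[Theorem 1.3]{Poonen}.
Assume that $k$ is infinite.
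For large $N$, the forms of degree $N$ vanishing on $\Sigma $
generate the ideal sheaf of $\Sigma $ and define an immersion of $\PP ^m\sm \Sigma $.
Over $\ol{k}$, a general such form is transverse to $T_1$ at $\Sigma $
by the first property.
By the second property and the classical Bertini theorem,
it is transverse to $T_1\sm \Sigma $ and $T_2$, and misses $\Sigma '$.
Since the $k$-points of an affine space are dense,
we can choose it over $k$.
\end{proof}

\begin{cor}\label{cor:curve}
Let $X\subset \PP ^m$ be a projective variety of dimension $n\ge 1$,
$\Delta \subset X$ a nonempty reduced closed subscheme of pure dimension $n-1$,
and $W\subset \Delta $ a nowhere dense closed subset
such that $X\sm W$ and $\Delta \sm W$ are smooth.
Let $\Sigma \subset X\sm \Delta $ be a finite set of closed points, and let $N\ge 1$.
Then, there exist forms $c_1,\ldots ,c_{n-1}$ of degrees at least $N$
whose common zero scheme $\Gamma $ in $X$ satisfies the following conditions$:$

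\nd {\rm (i)} $\Sigma \subset \Gamma \subset X\sm W$.

\nd {\rm (ii)} $\Gamma $ is smooth of pure dimension one,
and $\Gamma \cap \Delta $ is finite and reduced.
\end{cor}
\begin{proof}
Let $X_j$ be the zero scheme of $c_1,\ldots ,c_j$ in $X$.
We choose the forms inductively so that $\Sigma \subset X_j$,
that $\dim (X_j\cap W)\le n-2-j$,
and that $X_j\sm W$ and $(X_j\cap \Delta )\sm W$
are smooth of pure dimensions $n-j$ and $n-1-j$.
This holds for $j=0$.
For $j\le n-2$, we obtain $c_{j+1}$ from Lemma~\ref{lem:Bertini}
with $T_1:=X_j\sm W$, $T_2:=(X_j\cap \Delta )\sm W$,
and $\Sigma '$ consisting of one closed point
on each irreducible component of $X_j\cap W$.
Then, $\Gamma :=X_{n-1}$ is as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:key}}\label{sect:proof of key}

Set $K:=k(U)$ and $L:=k(V)$.
The order of the choices below matters:
the integer $r$ is fixed in Step 1, before the curve is chosen in Step 2.

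\smallskip

\nd {\bf Step 1. Boundary.}
Let $X$ be a normal projective variety containing $U$ as an open subset.
By graded prime avoidance, there exist nonzero forms $s_1,s_2,s_3$ on $X$
of positive degrees such that none of them vanishes at a point of $\Sigma $,
the form $s_1$ vanishes on $X\sm U$,
and no two of their zero sets have a common irreducible component.
After a Veronese embedding,
we may assume that $s:=s_1s_2s_3$ is a linear form.
Let $\Delta $ be its zero set with the reduced structure.
Note that $\Sigma \subset X\sm \Delta \subset U$.

Since $X$ is normal, its semilocal ring $\cO $ at the generic points of $\Delta $
is a principal ideal domain.
Let $h$ generate the Jacobson radical of $\cO $.
Choose a primitive element of $L/K$ that is integral over $\cO $,
and let $F\in \cO [T]$ be its minimal polynomial.
Since $L/K$ is separable, $\disc F$ is nonzero,
and so divides $h^r$ in $\cO $ for some $r\ge 0$.
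Hence, there exists a smooth affine open subset $X^\circ $ of $X$,
containing the generic points of $\Delta $,
for which the following conditions hold:

\smallskip

\nd (B1) $h\in \cO (X^\circ )$ generates the ideal of $\Delta \cap X^\circ $,
and $\Delta \cap X^\circ $ is smooth;

\nd (B2) $F\in \cO (X^\circ )[T]$, and $\disc F$ divides $h^r$ in $\cO (X^\circ )$.

\smallskip

\nd
Set $N:=2r+1$ and $W:=\Delta \sm X^\circ $.
Then, $W$ is nowhere dense in $\Delta $,
and $X\sm W=(X\sm \Delta )\cup X^\circ $ is smooth.
By (B1), distinct components of $\Delta $ do not meet in $X^\circ $.
Hence, no two of $s_1,s_2,s_3$ have a common zero in $X^\circ $.

\smallskip

\nd {\bf Step 2. Family of curves.}
Take $c_1,\ldots ,c_{n-1}$ and $\Gamma $ as in Corollary~\ref{cor:curve},
and set $N_i:=\deg c_i\ge N$.
Let $t_1,\ldots ,t_{n-1}$ be the coordinates of $\A ^{n-1}$.
Consider the closed subscheme of $X\times \A ^{n-1}$ given by
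\begin{equation}\label{eq:family}
c_i=t_is^{N_i}\qquad (i=1,\ldots ,n-1).
\end{equation}
It is projective over $\A ^{n-1}$, and its fiber over the origin is $\Gamma $.
The smooth curve $\Gamma $ is cut out by $n-1$ equations in the smooth variety $X\sm W$.
By the Jacobian criterion,
(\ref{eq:family}) is smooth over $\A ^{n-1}$ of relative dimension one along $\Gamma $.
By properness, the same holds over an affine open neighborhood $B$ of the origin.
Let $\cC \to B$ be the restriction of (\ref{eq:family}) to $B$.

The part of $\cC $ lying over $\Delta $ is $(\Gamma \cap \Delta )\times B$.
Its complement is the graph of the restriction of
$$
g:=(c_1/s^{N_1},\ldots ,c_{n-1}/s^{N_{n-1}}):X\sm \Delta \to \A ^{n-1}
$$
to $U':=g^{-1}(B)$, and we identify it with $U'$.
Since $\cC $ is smooth of pure dimension $n$ and $\Gamma \cap \Delta $ is finite,
$U'$ is dense in $\cC $.
Thus, $\cC $ is a variety with function field $K$.
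We have $\Sigma \subset U'$, because $\Sigma \subset \Gamma \sm \Delta $.

\smallskip

\nd {\bf Step 3. Normalization.}
Let $\cD $ be the normalization of $\cC $ in $L$.
It is finite over $\cC $, and hence projective over $B$.
The preimage of $U'$ in $\cD $ is $V_{U'}$,
which is smooth over $B$ since it is \'etale over $U'$.
Set $E:=(\cD \sm V_{U'})_{\rm red}$.

Take $x\in \Gamma \cap \Delta $, and let $\kappa $ be its residue field.
By Corollary~\ref{cor:curve} and (B1),
$x$ lies in $X^\circ $, and $h$ is a uniformizer of $\cO _{\Gamma ,x}$.
Hence, $\cO _{\Gamma ,x}/(h^N)=\kappa [h]/(h^N)$.
Choose an affine open neighborhood $X_x\subset X^\circ $ of $x$
that contains no other point of $\Gamma \cap \Delta $
and on which $\cO _X(1)$ is trivial.
Write $\cC \cap (X_x\times B)=\Spec Q$.
On $X_x$, the function $h$ divides $s$.
Since $N_i\ge N$, the equations (\ref{eq:family}) reduce to $c_i=0$ modulo $h^N$.
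Consequently,
$$
Q/h^NQ=\bigl( \cO (X_x)/(c_1,\ldots ,c_{n-1},h^N)\bigr) \otimes _k\cO (B)
=\bigl( \kappa [h]/(h^N)\bigr) \otimes _k\cO (B).
$$
The coefficients of $F$ belong to $\cO (X_x)$,
so their images lie in the first factor.
Thus, $(Q,h,F)$ is constant to order $2r+1$.
By (B2), Proposition~\ref{prop:principle} applies.
Since $x$ is arbitrary,
$E$ is finite \'etale over $B$ and $\cD \to B$ is smooth along $E$.
Therefore, $V_{U'}\to B$ is an elementary fibration.

Finally, let $C$ be a connected component of a geometric fiber of $\cD \to B$.
It is a projective curve that maps finitely to the base change of $X$,
so each $s_i$ vanishes at some point of $C$.
Such a point belongs to $E$ and lies over $\Gamma \cap \Delta \subset X^\circ $.
By the last remark of Step 1, the three points so obtained are distinct.
Hence, the fibration is well marked, and Theorem~\ref{thm:key} follows.
\qed

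\begin{example}
In Example~\ref{ex:fail}, replace the lines $x=t$
by the curves $x=1+th^N$, where $N\ge p$.
With $w:=z-1$, the equation of the cover becomes
$$
w^p=h^{p-1}(1+w+th^{N-p+1}).
$$
Hence, the place $h=0$ of the generic curve is totally ramified,
and the place above it has residue field $k(t)$.
\end{example}

\part{Construction of Galois alterations}

We derive Theorems~\ref{thm:open} and \ref{thm:main} in \S~\ref{sect:proof}
from Theorem~\ref{thm:key} and three lemmas,
whose proofs are postponed to \S~\ref{sect:lemmas}.
The use of stable curves follows de Jong~\cite{dJ},
and that of toroidal resolution follows Abramovich--de Jong~\cite{AdJ}.

\section{Proofs of Theorems~\ref{thm:open} and \ref{thm:main}}\label{sect:proof}

\subsection{Key lemmas}

The first lemma shows that condition (ii) of Theorem~\ref{thm:open}
becomes automatic after shrinking $U$.

\begin{llem}\label{lem:extend}
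Let $V$ be a variety, $\Sigma \subset V$ a nonempty finite set of closed points,
and $\mu :V\to P$ a morphism to a projective $k$-scheme.
Then, $\Sigma $ has an open neighborhood $V_0$ with the following property$:$
for every smooth variety $Y$, every snc divisor $D\subset Y$,
and every morphism $Y\sm D\to V_0$,
the composite $Y\sm D\to P$ extends to $Y$.
\end{llem}

\begin{llem}\label{lem:moduli}
Let $V\to B_1$ be a well marked elementary fibration
whose completion $\cD $ has geometrically connected fibers.
Then, there exist a cover $B_2\to B_1$, a projective $k$-scheme $P_0$,
a stable pointed curve over $P_0$, and a morphism $\nu :B_2\to P_0$
such that the pullback of this curve is $\cD \times _{B_1}B_2$,
with $V\times _{B_1}B_2$ as the complement of the marked sections.
\end{llem}

\begin{llem}\label{lem:resolve}
Let $\ol{B'}$ be a good compactification of $(B',G_0)$,
and $\ol{\cD }\to \ol{B'}$ a stable pointed curve that is smooth over $B'$.
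Let $V'$ be the complement of the marked sections in the preimage of $B'$.
Assume that a finite group $G$ acts on $V'$,
and that $V'\to B'$ is equivariant for a homomorphism $G\to G_0$.
Then, $(V',G)$ has a good compactification.
\end{llem}

\subsection{Induction}

We prove Theorem~\ref{thm:open} by induction on $n:=\dim U$.
We may assume that $\Sigma \ne \emptyset $.
Passing to the Galois closure, we may also assume that $V\to U$ is Galois.
If $n=0$, then $U':=U$ and $\ol{V'}:=V$ have the required properties.

Assume that $n\ge 1$.
Apply Lemma~\ref{lem:extend} to $\mu $ and the preimage of $\Sigma $ in $V$.
The image of $V\sm V_0$ in $U$ is closed and misses $\Sigma $.
After removing it from $U$, we have $V=V_0$.
Then, (ii) follows from (i), so it remains to achieve (i).

By Theorem~\ref{thm:key}, after shrinking $U$ around $\Sigma $ again,
there exists a morphism $g:U\to B$ to an open subset of $\A ^{n-1}$
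such that $V\to B$ is a well marked elementary fibration.
Let $\cD $ be its completion,
and $\cD \to B_1\to B$ the Stein factorization.
Since $\cD $ is connected, and smooth and proper over $B$,
the morphism $B_1\to B$ is a cover.
Hence, $V\to B_1$ satisfies the assumptions of Lemma~\ref{lem:moduli}.
Let $B_2$ and $\nu :B_2\to P_0$ be as in that lemma.

Apply the induction hypothesis to $B$, the set $g(\Sigma )$,
the cover $B_2\to B$, and $\nu $.
We obtain an open subset $B^\circ \supset g(\Sigma )$,
a Galois cover $B'\to B^\circ $ with group $G_0$,
a $B$-morphism $B'\to B_2$,
and a good compactification $\ol{B'}$ of $(B',G_0)$
to which $B'\to P_0$ extends.
Pulling back the curve over $P_0$,
we get a stable pointed curve $\ol{\cD }\to \ol{B'}$
whose restriction to $B'$ is $\cD \times _{B_1}B'$.
Set
$$
U':=g^{-1}(B^\circ )\supset \Sigma \quad \text{and}\quad V':=V\times _{B_1}B'.
$$
Then, $V'$ is finite \'etale over $V_{U'}$, and hence over $U'$.
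It is a variety, since it is a nonempty open subset of
the smooth connected scheme $\cD \times _{B_1}B'$.

The field $k(V')$ is the compositum of $k(V)$ and $k(B')$.
The extensions $k(V)/k(U)$ and $k(B')/k(B)$ are Galois,
and $k(B)\subset k(U)$ because the fibration comes from $U$.
Hence, $k(V')/k(U)$ is Galois, and its group $G$ preserves $k(B')$.
Thus, $V'\to U'$ is a Galois cover,
and $V'\to B'$ is equivariant for the restriction map $G\to G_0$.
By Lemma~\ref{lem:resolve}, $(V',G)$ has a good compactification.
This proves Theorem~\ref{thm:open}.
\qed

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $X$ is quasi-projective.
Indeed, otherwise $\Sigma =\emptyset $,
and Chow's lemma gives a projective birational morphism $X_1\to X$
with $X_1$ quasi-projective.
In the fiber product over $X$ of the $H$-translates of this morphism,
the closure of the generic point of $X$ is a quasi-projective $H$-variety,
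projective and birational over $X$.
We replace $X$ by it, and $Z$ by its preimage.

Next, let $X_2$ be a projective closure of $X$,
and $\ol{X}$ the closure of the image of the immersion
$X\to \prod _{\eta \in H}X_2$, $x\mapsto (\eta x)_\eta $.
Then, $\ol{X}$ is a projective $H$-variety containing $X$ as an open subset.
Set $Z':=Z\cup (\ol{X}\sm X)$ with the reduced structure,
and let $P\to \ol{X}$ be the blow-up along $Z'$.

Let $V$ be the set of smooth points of $X\sm Z$ with trivial inertia groups.
It is an $H$-stable dense open subset containing $\Sigma $,
and $V\to U:=V/H$ is a Galois cover of a smooth quasi-projective variety.
Apply Theorem~\ref{thm:open} to this cover, the image of $\Sigma $,
and the open immersion $V\to P$.
Set $\ol{Y}:=\ol{V'}$, and let $\ol{\pi }$ be the composite $\ol{Y}\to P\to \ol{X}$.
Restriction of automorphisms gives a surjection
$$
G=\Gal (k(V')/k(U))\to \Gal (k(V)/k(U))=H.
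$$
The morphism $\ol{\pi }$ is equivariant on the dense open subset $V'$,
and hence everywhere.
Let $Y:=\ol{\pi }^{-1}(X)$, and let $\pi :Y\to X$ be the restriction of $\ol{\pi }$.

We have $k(Y)^G=k(U)=k(X)^H$, which is (i).
The set $\ol{\pi }^{-1}(Z')$ is $G$-stable and misses $V'$.
It is the support of an effective Cartier divisor,
since $\ol{\pi }$ factors through $P$.
Hence, it is a union of components of $\ol{Y}\sm V'$, which gives (ii).
Finally, $V'\to V_{U'}$ is finite,
so the dense open subset $V'$ of $\pi ^{-1}(V_{U'})$ is also closed.
Thus, $\pi ^{-1}(V_{U'})=V'$, and (iii) follows.
\qed

\section{Proofs of the key lemmas}\label{sect:lemmas}

\subsection{Proof of Lemma~\ref{lem:extend}}

The following elementary fact takes the place of
de Jong's three point argument in \cite[\S~4]{dJ}.

\begin{lem}\label{lem:three}
Let $D$ be an snc divisor on a smooth variety $Y$,
and $\varphi :Y\sm D\to \PP ^1$ a morphism
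whose image misses three closed points.
Then, $\varphi $ extends to $Y$.
\end{lem}
\begin{proof}
We have to show that the closure of the graph of $\varphi $
maps isomorphically to $Y$.
This can be checked over $\ol{k}$, one component at a time.
Hence, we may assume that $k=\ol{k}$,
and that $\varphi $ and $\varphi -1$ are units on $Y\sm D$.

Let $y\in Y$ be a closed point,
and $x_1,\ldots ,x_n$ regular parameters at $y$
such that $D$ is given by $x_1\cdots x_m=0$.
Since $\cO _{Y,y}$ is factorial, we can write $\varphi =ua/b$,
where $u$ is a unit, and $a$ and $b$ are coprime monomials in $x_1,\ldots ,x_m$.
It suffices to show that $a=1$ or $b=1$.
Suppose not.
Then, $ua-b=(\varphi -1)b$ vanishes at $y$ but nowhere off $D$,
so it is divisible by some $x_i$.
As $a$ and $b$ are coprime, $x_i$ divides neither of them.
Thus, $ua=b$ holds in the regular local ring $\cO _{Y,y}/(x_i)$,
where $a$ and $b$ are still nontrivial coprime monomials in regular parameters.
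This contradicts unique factorization.
\end{proof}

We now prove Lemma~\ref{lem:extend}.
By repeated use of graded prime avoidance,
there exist forms $f_0,\ldots ,f_m$ on $P$ of positive degrees without common zero,
none of which vanishes at a point of $\mu (\Sigma )$.
Taking powers, we may assume that they have the same degree.
Then, $\rho :=(f_0:\cdots :f_m):P\to \PP ^m$ is finite.
The functions $\varphi _{ij}:=\mu ^*(f_i/f_j)$ are units near $\Sigma $.
Choose a set $S\subset \PP ^1$ of three closed points
disjoint from all $\varphi _{ij}(\Sigma )$.
Let $V_0\supset \Sigma $ be the open set on which
no $\mu ^*f_i$ vanishes and no $\varphi _{ij}$ takes a value in $S$.

Let $Y\sm D\to V_0$ be as in the statement, and take $y\in Y$.
By Lemma~\ref{lem:three}, for all $i$ and $j$,
the pullback of $\varphi _{ij}$ or of $\varphi _{ji}=\varphi _{ij}^{-1}$
is regular at $y$.
Since $\varphi _{ij}\varphi _{jl}=\varphi _{il}$,
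there exists $j$ such that the pullbacks of
$\varphi _{0j},\ldots ,\varphi _{mj}$ are all regular at $y$.
Hence, the composite $Y\sm D\to P\to \PP ^m$ extends to $Y$.
The closure of the graph of $Y\sm D\to P$ in $Y\times _{\PP ^m}P$
is finite and birational over the normal variety $Y$.
It is therefore isomorphic to $Y$, and gives the extension.
\qed

\subsection{Proof of Lemma~\ref{lem:moduli}}

We use two facts on stable curves of genus $\gamma $ with $m\ge 3$ marked points
(see \cite{DM,Knudsen} and \cite[2.24]{dJ}).

\smallskip

\nd (S1) Let $\mathcal{M}_{\gamma ,m}$ be the moduli stack
of smooth $m$-pointed curves over $k$.
There exist a scheme $M$, a finite \'etale surjection $M\to \mathcal{M}_{\gamma ,m}$,
and a projective $k$-scheme $P_0$ containing $M$ as an open subscheme,
such that the universal curve over $M$ extends to a stable pointed curve over $P_0$.
(Here, $M$ is given by a level structure of prime order $\ell \ge 3$ with $\ell \ne p$.)

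\nd (S2) The scheme of isomorphisms between two stable $m$-pointed curves
over a scheme is finite over that scheme.

\smallskip

Let $\gamma $ be the genus of $\cD \to B_1$,
and $m\ge 3$ the degree of $E=(\cD \sm V)_{\rm red}$ over $B_1$.
Over some cover $B_1'\to B_1$, the divisor $E$ splits into $m$ disjoint sections.
They define a morphism $B_1'\to \mathcal{M}_{\gamma ,m}$.
Let $B_2$ be a connected component of $B_1'\times _{\mathcal{M}_{\gamma ,m}}M$,
and $\nu $ the composite $B_2\to M\subset P_0$.
\qed

\subsection{Proof of Lemma~\ref{lem:resolve}}

We call an open immersion $V\subset T$ of varieties {\it toroidal}
if, at every closed point of $T_{\ol{k}}$,
it is formally isomorphic to the inclusion of the torus in a normal toric variety.
Equivalently, the \'etale log structure defined by $T\sm V$ is log regular.
The canonical resolution of log regular schemes
(see \cite[\S~3.4]{IT8} and \cite{Niziol}) yields the following statement.

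\smallskip

\nd (R) If $V\subset T$ is toroidal,
then there exists a projective resolution $T'\to T$ that is an isomorphism over $V$,
such that $T'\sm V$ is a normal crossings divisor
and every automorphism of $T$ preserving $V$ lifts to $T'$.

\smallskip

We first extend the action of $G$ to the projective variety $\ol{\cD }$.
Take $\sigma \in G$, and let $\sigma _0$ be its image in $G_0$.
The generic fiber of $\ol{\cD }\to \ol{B'}$
is the smooth completion of that of $V'\to B'$.
Hence, $\sigma $ induces an isomorphism between the generic fibers
of $\ol{\cD }$ and $\sigma _0^*\ol{\cD }$,
which respects the marked points after renumbering them.
Since $\ol{B'}$ is normal,
(S2) shows that this isomorphism extends over $\ol{B'}$.
Thus, $\sigma $ extends to an automorphism of $\ol{\cD }$.
The extension is unique, so we obtain an action of $G$.

Next, we check that $V'\subset \ol{\cD }$ is toroidal.
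Let $\cO =\ol{k}[[t_1,\ldots ,t_d]]$ be the complete local ring
of $\ol{B'}_{\ol{k}}$ at a closed point,
with boundary $t_1\cdots t_e=0$.
At a smooth point of the fiber, the complete local ring of $\ol{\cD }_{\ol{k}}$ is $\cO [[u]]$,
and the complement of $V'$ is $t_1\cdots t_e=0$ or $ut_1\cdots t_e=0$.
At a node, it is $\cO [[u,v]]/(uv-a)$ for some $a\in \cO $ (see \cite[2.23]{dJ}),
and the complement of $V'$ is $t_1\cdots t_e=0$.
Since the curve is smooth over $B'$,
the element $a$ is a unit times a monomial in $t_1,\ldots ,t_e$,
and the unit can be absorbed into $u$.
All these local models are toric.

By (R), we obtain a smooth projective $G$-variety $T'\supset V'$
whose boundary has normal crossings.
The canonical sequence of blow-ups of the boundary strata
in \cite[7.2]{dJ} is $G$-equivariant, does not change $V'$,
and turns the boundary into a $G$-strict snc divisor.
The result is a good compactification of $(V',G)$.
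\qed

\section{Consequences of Theorem~\ref{thm:main}}\label{sect:consequence}

In this section, $X$ is any variety over $k$,
and $Y$, $G$ and $\pi $ are given by Theorem~\ref{thm:main} with $H$ trivial.

\subsection{Resolution by stacks}

\begin{cor}
Let $Z\subsetneq X$ be a closed subset.
Then, there exist a smooth integral Deligne--Mumford stack $\mathcal{Y}$
and a proper morphism $\mathcal{Y}\to X$
that is an isomorphism over a dense open subset of $X$,
such that the preimage of $Z$ is an snc divisor.
If $X$ is quasi-projective, this open subset can be chosen to contain
any finite set of smooth closed points of $X\sm Z$.
\end{cor}
\begin{proof}
Set $\mathcal{Y}:=[Y/G]$.
By Theorem~\ref{thm:main} (i),
the morphism $\pi $ is a $G$-torsor over the open subset in (iii).
Hence, $\mathcal{Y}\to X$ is an isomorphism there.
The assertion on $Z$ follows from (ii).
\end{proof}

Taking generic fibers extends Theorem~\ref{thm:intro} to some imperfect fields.

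\begin{cor}
Let $k_1$ be a finitely generated extension of $k$.
Then, Theorem~{\rm \ref{thm:intro}} holds for varieties over $k_1$,
with ``smooth'' replaced by ``regular''.
\end{cor}
\begin{proof}
A variety over $k_1$ is the generic fiber of a dominant morphism $X\to S$
of varieties over $k$ with $k(S)=k_1$.
The composite $Y\to X\to S$ is $G$-invariant.
Its generic fiber is regular and has the required properties.
\end{proof}

\subsection{Further applications}

The singular locus can be pushed into arbitrarily high codimension
within a stable birational class.

\begin{cor}
For every $c\ge 1$, there exists $m\ge 0$ such that $X\times \PP ^m$
is birational to a normal projective variety
whose singular locus has codimension at least $c$.
\end{cor}
\begin{proof}
Let $W:=k[G]^{\oplus c}$ and $m:=\dim W-1$.
For $1\ne \sigma \in G$, every eigenspace of $\sigma $ in $\ol{k}[G]$
has dimension at most $|G|/2$.
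Hence, $G$ acts freely on $\ol{Y}\times \PP (W)$
outside a closed subset of codimension at least $c$.
The quotient $(\ol{Y}\times \PP (W))/G$ is normal and projective,
and is smooth outside the image of this subset.
Since $k(Y)/k(X)$ is Galois with group $G$,
its generic fiber over $\ol{Y}/G$ is the projective space
of the $k(X)$-vector space $(k(Y)\otimes _kW)^G$ by Galois descent.
Thus, the quotient is birational to $X\times \PP ^m$.
\end{proof}

\begin{cor}
The Grothendieck group of varieties over $k$ is generated by the classes
of quotients of smooth projective varieties by finite groups.
\end{cor}
\begin{proof}
The varieties $X$ and $\ol{Y}/G$ have isomorphic dense open subsets.
Hence, $[X]-[\ol{Y}/G]$ is a combination of classes of smaller dimension,
and we conclude by induction.
\end{proof}

\end{document}
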